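\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem*{mt}{Main Theorem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\vep}{\varepsilon}

\begin{document}

\title{The ternary divisor problem and iterated stationary phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the error term in the divisor problem for $d_3(n)$ is $O(x^{17/38+\vep})$. This improves the exponent $43/96$ obtained by Kolesnik in 1981. The same bound holds for the number of ideals in a cyclic cubic field.
\end{abstract}

\maketitle

\section{Introduction}

Many questions about the average order of an arithmetic function lead to exponential sums in several variables. One of the oldest is the problem of Piltz for $d_3(n)$, the number of ordered factorizations $n=abc$. It asks for the size of
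\begin{equation*}
\Delta_3(x)=\sum_{n\le x}d_3(n)-\operatorname*{Res}_{s=1}\frac{\zeta(s)^3x^s}{s}.
\end{equation*}
One expects $\Delta_3(x)\ll x^{1/3+\vep}$, and the exponent $1/3$ cannot be lowered (see \cite[Ch.~XII]{Ti}). A formula of Vorono\"{\i} type expresses $\Delta_3(x)$ through the sums
\begin{equation}\label{eq:triple}
\sum_{a\asymp A}\sum_{b\asymp B}\sum_{c\asymp C}e\big(3(xabc)^{1/3}\big),\qquad e(z)=e^{2\pi iz}.
\end{equation}
In this paper we estimate \eqref{eq:triple} by applying stationary phase several times in succession, and deduce that
\begin{equation*}
\Delta_3(x)\ll_\vep x^{17/38+\vep}.
\end{equation*}
This is a new upper bound, but it remains far from the conjecture.

We recall the earlier work. The exponent $1/2$ goes back to Vorono\"{\i} and Landau. Among the later values are $37/75$, due to Atkinson \cite{At}, and $5/11$, due to Chen \cite{Ch}. Kolesnik \cite{Ko} reached $43/96=0.44791\ldots$ in 1981, and we know of no improvement since. For comparison, $17/38=0.44736\ldots$. M\"uller \cite{Mu} obtained the exponent $43/96$ for the number of ideals in a cubic field.

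Van der Corput's method alternates differencing with Poisson summation. In several variables it meets two difficulties. First, a Poisson summation in some of the variables leaves a weight depending on the others, and that weight has to be smooth enough for the next step. Here we follow K{\i}ral, Petrow and Young \cite{KPY}, whose point is that the weight produced by stationary phase is again \emph{inert} in all remaining variables, so that the process can be repeated. Second, the Hessian of a differenced phase may vanish. General estimates for multiple sums have to allow for this, and pay for it with additional terms (see \cite[Ch.~6]{GK}).

Our first step is to combine $a$ and $b$ into one variable, remove its coefficients by Cauchy's inequality, and apply Poisson summation to it. This device is familiar from the work of Vinogradov and Chen on the sphere problem (see \cite{CI}). It leaves a double sum whose phase is close to $u^{-1}v^{3/2}$. Differencing in several directions at once, as in Heath-Brown \cite{HB}, and differencing again after Poisson summation, as in Guo \cite{Guo}, are also known techniques. What we add is that for this particular phase they can be combined with no loss. Every directional derivative of $u^{-1}v^{3/2}$ has nonvanishing Hessian. After one more Legendre transform and one more differencing the Hessian can vanish, but only in a mild way which does not affect the final exponent.

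Section \ref{sec:inert} sets up the sums we use and collects the operations on them. The Main Theorem is stated in Section \ref{sec:main}. In Section \ref{sec:example} we follow the argument through the range of parameters which determines the exponent, and Section \ref{sec:proof} contains the proof.

\section{Sums with inert weights}\label{sec:inert}

\subsection{Basic definitions}
Throughout, $x$ is large, and functions belong to families which depend on $x$ and on other parameters.

\begin{definition}
A family of smooth functions is \emph{inert} if its members are supported in a fixed compact set and each partial derivative is bounded uniformly in the family. A \emph{phase} is a real smooth function, defined within a fixed distance of the support of the weight it accompanies, whose derivatives are bounded in the same sense. We write $\psi\approx\psi_0$ if, for some fixed $\eta>0$, the function $\psi-\psi_0$ and each of its derivatives are $O(x^{-\eta})$.
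\end{definition}

Up to a translation and a finite partition of unity, these are the $1$-inert families of \cite{KPY}. For $k\in\{1,2\}$ and $M=(M_1,\dots,M_k)$ with $M_i\ge1$, write $z/M=(z_1/M_1,\dots,z_k/M_k)$. Given an inert $w$, a phase $\psi$ and $F>0$, put
\begin{equation*}
\cS(w,F\psi;M)=\frac1{M_1\cdots M_k}\sum_{z\in\Z^k}w(z/M)\,e\big(F\psi(z/M)\big).
\end{equation*}
The trivial bound is $\cS\ll1$.

{\bf Convention.} Implied constants are uniform in the families, and may depend on $\vep$ and on a large exponent $A$. The value of $\vep$ may change from line to line, and $|\cdot|$ is the maximum norm. We shall check conditions on phases for explicit models $\psi_0$, which depend smoothly on parameters in a compact set. The conditions used in the proofs are open conditions on finitely many derivatives. By compactness they then hold uniformly for all $\psi\approx\psi_0$, on each piece of a fixed finite partition of unity. We make such partitions without further comment, so the support of a weight may always be taken to have sufficiently small fixed diameter.

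\subsection{Poisson summation}
We use the following case of the Main Theorem of \cite{KPY}. (For this case one may also consult \cite[Theorem 7.7.6]{Ho}.)

\begin{thm}[\cite{KPY}]\label{thm:KPY}
Let $w(\xi,\zeta)$ be inert, where $\xi\in\R$ and $\zeta\in\R^m$. Suppose that it is supported in a box on which $\psi$ is a phase with $|\partial_\xi^2\psi|\gg1$, and that for each $\zeta$ the derivative $\partial_\xi\psi$ vanishes at a point $\xi_0(\zeta)$ of the box. Then for $F\ge1$,
\begin{equation*}
\int_\R w(\xi,\zeta)e(F\psi(\xi,\zeta))\,d\xi=F^{-1/2}W(\zeta)\,e\big(F\psi(\xi_0(\zeta),\zeta)\big)+O(F^{-A}),
\end{equation*}
where $W$ is inert.
\end{thm}

Now let $\xi\in\R^k$ and suppose $|\det\nabla_\xi^2\psi|\gg1$. Locally we define the Legendre transform
\begin{equation*}
\psi^*(y,\zeta)=\psi(\xi,\zeta)-y\cdot\xi,\qquad\text{where }\nabla_\xi\psi(\xi,\zeta)=y.
\end{equation*}
By the implicit function theorem $\psi^*$ is a phase, and $\psi\approx\psi_0$ implies $\psi^*\approx\psi_0^*$.

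\begin{lemma}\label{lem:B}
Let $w(\xi,\zeta)$ be inert with small support, on which $|\det\nabla^2_\xi\psi|\gg1$. Let $F\ge1$ and $V_i=F/M_i$. Then
\begin{equation}\label{eq:B}
\cS\big(w(\cdot,\zeta),F\psi(\cdot,\zeta);M\big)=F^{-k/2}\sum_{\nu\in\Z^k}w^*(\nu/V,\zeta)\,e\big(F\psi^*(\nu/V,\zeta)\big)+O(F^{-A}).
\end{equation}
Here $w^*(y,\zeta)$ is inert in all its variables, and is supported where $y$ is close to the values of $\nabla_\xi\psi$. In particular, for all $F>0$,
\begin{equation}\label{eq:Bbound}
\cS\ll\prod_{i=1}^k\big(F^{-1/2}+F^{1/2}/M_i\big).
\end{equation}
\end{lemma}

\begin{proof}
Poisson summation gives $\cS=\sum_\nu I(\nu/V)$, where
\begin{equation*}
I(y)=\int_{\R^k} w(\xi,\zeta)\,e\big(F(\psi(\xi,\zeta)-y\cdot\xi)\big)\,d\xi.
\end{equation*}
If $y$ is at distance $\gg1$ from the values of $\nabla_\xi\psi$, then $I(y)\ll(F(1+|y|))^{-A}$ by integration by parts. We may therefore insert an inert cutoff in $y$ and regard $y$ as another auxiliary variable. Since the supports are small, the inverse function theorem provides the stationary points in a somewhat larger box.

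For $k=1$ we apply Theorem \ref{thm:KPY}. For $k=2$ we first rotate $\xi$ so that the Hessian is diagonal at one point of the support. Then $|\psi_{11}|\gg1$ throughout, and we apply Theorem \ref{thm:KPY} in $\xi_1$. The new weight is inert, and the new phase has second derivative $\det\nabla_\xi^2\psi/\psi_{11}$ in $\xi_2$, so the theorem applies a second time. Summing the errors over $\nu$ costs a factor $O(F^k)$, which is absorbed by changing $A$.

The sum in \eqref{eq:B} has $\ll\prod(1+V_i)$ terms. This gives \eqref{eq:Bbound} for $F\ge1$, and for $F<1$ that bound is trivial.
\end{proof}

\subsection{Differencing}
For $h\in\Z^k\setminus\{0\}$, put $\bar h=h/M$ and
\begin{equation*}
w_h(\xi)=w(\xi+\bar h)\overline{w(\xi)},\qquad
\psi_h(\xi)=\frac{\psi(\xi+\bar h)-\psi(\xi)}{|\bar h|},\qquad
\cS_h=\cS(w_h,F|\bar h|\psi_h;M).
\end{equation*}

\begin{lemma}\label{lem:A}
Let $M_i\le x$ and $0<\rho\le x^{-\eta}$, with $\eta>0$ fixed. For $0<|\bar h|\le\rho$ the weight $w_h$ is inert and $\psi_h\approx|\bar h|^{-1}\bar h\cdot\nabla\psi$. Moreover
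\begin{equation*}
|\cS(w,F\psi;M)|^2\ll\frac1{\rho^kM_1\cdots M_k}+(\log x)\max_{0<|\bar h|\le\rho}\frac{|\bar h|}{\rho}|\cS_h|.
\end{equation*}
The same bound holds if a factor $e(\omega\cdot z)$, with $\omega\in\R^k$, is inserted in the sum on the left.
\end{lemma}

\begin{proof}
The first assertion follows from Taylor's formula. Average the sum over the shifts with $0\le h_i\le\rho M_i$ and apply Cauchy's inequality. With $H=\prod(1+\rho M_i)$ this gives
\begin{equation*}
|\cS|^2\ll\frac1H+\frac1H\sum_{0<|\bar h|\le\rho}|\cS_h|.
\end{equation*}
A linear term in the phase contributes only a constant of modulus one to each $\cS_h$. For $\sigma\le1$, there is no nonzero $h$ with $|\bar h|\le\sigma\rho$ unless $\sigma\rho\max M_i\ge1$. In that case there are $\ll\prod(1+\sigma\rho M_i)\ll\sigma H$ of them. A dyadic decomposition of $|\bar h|$ finishes the proof.
\end{proof}

\subsection{Degenerate phases}
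The classical second derivative test \cite[Theorem 2.2]{GK} states that if $|\phi''|\asymp\Lambda$ on an interval of length at most $M$, where $M\ge1$, then the sum of $e(\phi(n))$ over that interval is $\ll M\Lambda^{1/2}+\Lambda^{-1/2}$. An inert weight may be included by partial summation. We need two extensions.

\begin{lemma}\label{lem:1D}
Let $k=1$, and suppose that $\sum_{j=2}^{\ell}|\psi^{(j)}|\gg1$ on the support of $w$. Then
\begin{equation*}
\cS(w,F\psi;M)\ll F^{1/2}/M+F^{-1/\ell}.
\end{equation*}
\end{lemma}

\begin{proof}
We may assume that $F\ge1$, and that $|\psi^{(j)}|\gg1$ for a single $j$ on an interval containing the support. The case $j=2$ is the second derivative test.

Let $j\ge3$ and $s_0=F^{2/j-1}$. By Rolle's theorem, any set on which $|\psi''|$ lies between two given values is a union of $O(1)$ intervals. The set where $|\psi''|\le s_0$ has measure $\ll s_0^{1/(j-2)}=F^{-1/j}$, so it contributes $\ll F^{-1/j}+1/M$. The set where $s<|\psi''|\le2s$ contributes $\ll(Fs)^{1/2}/M+(Fs)^{-1/2}$. Summing over dyadic $s$ with $s_0\le s\ll1$ gives the result.
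\end{proof}

\begin{definition}
A smooth function $\psi$ of two variables is \emph{tame} at $\xi_0$ if $\nabla^2\psi(\xi_0)$ is not the zero matrix, and there is no smooth curve $\xi(s)$ with
\begin{equation*}
\xi(0)=\xi_0,\qquad \xi'(0)\ne0,\qquad \nabla\psi(\xi(s))=\nabla\psi(\xi_0)+O(s^4).
\end{equation*}
\end{definition}

\begin{lemma}\label{lem:2D}
Let $k=2$ and $M_1\le M_2$. Suppose $\psi\approx\psi_0$, where $\psi_0$ belongs to a compact family of models which are tame at every point. Then
\begin{equation*}
\cS(w,F\psi;M)\ll\frac{F}{M_1M_2}+\frac{F^{1/4}}{M_1}+F^{-3/4}.
\end{equation*}
\end{lemma}

\begin{proof}
We may assume $F\ge1$. Near a point where $\det\nabla^2\psi_0\ne0$, the bound follows from \eqref{eq:Bbound}.

At any other point $\xi_0$ the Hessian of $\psi_0$ is symmetric of rank one, so $\partial_i^2\psi_0\ne0$ for some $i$. Let $j$ be the other index, and take the Legendre transform $\psi_0^*(y,\xi_j)$ in the variable $\xi_i$ alone. For fixed $y$, the derivative $\partial_j\psi_0^*$ is the value of $\partial_j\psi_0$ along the curve $\partial_i\psi_0=y$, parametrized by $\xi_j$. Suppose that $\partial_j^2\psi_0^*$, $\partial_j^3\psi_0^*$ and $\partial_j^4\psi_0^*$ all vanished at the point corresponding to $\xi_0$. Then this curve would contradict tameness. So one of them is nonzero, and this condition is open.

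We now apply Lemma \ref{lem:B} in $\xi_i$, with $\xi_j$ as the auxiliary variable. For each of the $O(1+F/M_i)$ values of $\nu$ we apply Lemma \ref{lem:1D} in $\xi_j$, with $\ell=4$. We obtain
\begin{equation*}
\cS\ll\big(F^{-1/2}+F^{1/2}/M_i\big)\big(F^{1/2}/M_j+F^{-1/4}\big),
\end{equation*}
which implies the stated bound.
\end{proof}

\section{The divisor problem}\label{sec:main}

\begin{mt}
Let $a(n)$ be either $d_3(n)$ or the number of integral ideals of norm $n$ in a fixed cyclic cubic field. Put $L(s)=\sum a(n)n^{-s}$ and
\begin{equation*}
\Delta(x)=\sum_{n\le x}a(n)-\operatorname*{Res}_{s=1}\frac{L(s)x^s}{s}.
\end{equation*}
Then for every $\vep>0$,
\begin{equation*}
\Delta(x)\ll x^{17/38+\vep}.
\end{equation*}
The implied constant depends only on $\vep$ and the field.
\end{mt}

For a cyclic cubic field we have $a=1*\chi*\overline{\chi}$, with $\chi$ a Dirichlet character. In both cases, therefore, $a$ is a convolution of three periodic functions. The other input is the truncated Vorono\"{\i} formula. For $d_3$ it may be found in \cite[\S12.4]{Ti}, and both cases are covered by \cite[Theorem 1.2]{FI}. We need it only for $N\asymp x^{25/38}$.

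\begin{lemma}[\cite{FI}]\label{lem:voronoi}
Let $\fd=1$ if $a=d_3$, and otherwise let $\fd$ be the discriminant of the field. For $1\le N\le x$,
\begin{equation*}
\Delta(x)=\frac{\fd^{1/6}x^{1/3}}{\pi\sqrt3}\sum_{n\le N}\frac{a(n)}{n^{2/3}}\cos\big(6\pi(nx/\fd)^{1/3}\big)+O\big(x^{2/3+\vep}N^{-1/3}\big).
\end{equation*}
\end{lemma}

\section{An example}\label{sec:example}

This section illustrates the proof and is not used in it. Put $X=x^{1/38}$. The error term in Lemma \ref{lem:voronoi} is $X^{17+\vep}$ when $N=X^{25}$. Consider \eqref{eq:triple} with
\begin{equation*}
AB=X^{16},\qquad C=X^9.
\end{equation*}
The phase has size $X^{21}$, and we have to save a factor $X^4$ over the trivial bound.

Write $n=ab$, apply Cauchy's inequality in $n$, and shift $c$ by $q\le X^8$. The diagonal is then acceptable, and we need the bound $X^{25}$ for a smooth sum over $n,c,q$ whose phase has size $X^{20}$. Poisson summation in $n$ gives $X^4$ dual terms of size $X^6$. Each multiplies a sum over $(c,q)$ with $X^{17}$ terms, so it remains to save $X^2$ in that sum. Its phase is close to a multiple of $c^{-1}q^{3/2}$.

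Next shift $(c,q)$ by the points of a box with sides $X^{5/2}$ and $X^{3/2}$. We must save $X^4$ in the differenced sums, whose phases have size up to $X^{27/2}$. The Hessian is nonzero for every direction of the shift, so Poisson summation in both variables saves $X^{7/2}$. It leaves a sum with inert weight over a box with sides $X^{9/2}$ and $X^{11/2}$, in which we must still save $X^{1/2}$.

Finally, shift the longer variable by at most $X$. The phase now has size $X^9$, and Lemma \ref{lem:1D} saves $X^{11/2-9/2}=X$, which is exactly enough.

When $C$ is smaller, the last shift has to be made in both variables. This is where Lemma \ref{lem:2D} is needed.

\section{Proof of the Main Theorem}\label{sec:proof}

The Main Theorem will follow from a bound for \eqref{eq:triple} in which only the longest variable is required to be smooth.

\begin{lemma}\label{lem:bilinear}
Let $P,C\ge1$ and $N=PC$, and suppose that $N\le x^{25/38}$ and $C\ge N^{1/3}$. Let $w$ be inert and supported in a fixed compact subset of $\R_{>0}^2$. For $|b_n|\le1$ and $\omega\in\R$,
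\begin{equation*}
S:=\sum_{n}\sum_c b_n\,w\Big(\frac nP,\frac cC\Big)e\big(3(xnc)^{1/3}+\omega c\big)\ll x^{17/38+\vep}\,\frac{N}{(xN)^{1/3}}.
\end{equation*}
\end{lemma}

The proof of Lemma \ref{lem:bilinear} rests on three properties of one explicit phase.

\begin{lemma}\label{lem:model}
Let $\theta\in\R^2\setminus\{0\}$ and $g=\theta\cdot\nabla(u^{-1}v^{3/2})$, for $u,v>0$.
\begin{enumerate}
\item The Hessian of $g$ is invertible at every point. Hence $g$ has a Legendre transform $g^*(y_1,y_2)$ near every point.
\item For each $\theta'\in\R^2\setminus\{0\}$, the function $\theta'\cdot\nabla g^*$ is tame at every point.
\item At every point, $\partial^jg^*/\partial y_2^j\ne0$ for some $j$ with $3\le j\le7$.
\end{enumerate}
\end{lemma}

Parts (2) and (3) allow us to estimate the dual sums which arise from part (1).

\begin{lemma}\label{lem:dual}
Suppose $\Phi\approx g^*$, where $\theta$ and $(u,v)$ range over compact subsets of $\R^2\setminus\{0\}$ and $\R_{>0}^2$. Let $1\le V_1\le V_2\le x$, $F_1>0$ and $Y\ge1$, let $w$ be inert, and put $\cS^*=\cS(w,F_1\Phi;V)$. Fix $\eta>0$.
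\begin{enumerate}
\item If $\rho':=Y(V_1V_2)^{-1/2}\le x^{-\eta}$ and $F_2=F_1\rho'$, then
\begin{equation*}
|\cS^*|^2\ll x^\vep\Big(Y^{-2}+\frac{F_2}{V_1V_2}+\frac{F_2^{1/4}}{V_1}+F_2^{-3/4}\Big).
\end{equation*}
\item If $\rho':=Y^2/V_2\le x^{-\eta}$ and $F_2=F_1\rho'$, then
\begin{equation*}
|\cS^*|^2\ll x^\vep\Big(Y^{-2}+\frac{F_2^{1/2}}{V_2}+F_2^{-1/6}\Big).
\end{equation*}
\end{enumerate}
\end{lemma}

We first deduce the Main Theorem from Lemma \ref{lem:bilinear}, and then prove the three lemmas in order. The proof of Lemma \ref{lem:bilinear} uses the other two.

\begin{proof}[Proof of the Main Theorem]
Let $x_1=x/\fd$ and $N_0=x_1^{25/38}/16$. Average Lemma \ref{lem:voronoi} over $N\in[N_0,2N_0]$ against a smooth probability density. Since $a(n)$ is real, this gives
\begin{equation*}
\Delta(x)\ll x^{17/38+\vep}+x^{1/3}\Big|\sum_m\frac{a(m)}{m^{2/3}}\,U\Big(\frac m{N_0}\Big)e\big(3(x_1m)^{1/3}\big)\Big|,
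\end{equation*}
where $U$ is a fixed smooth function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

Open the triple convolution. In each of the three factors of $m$, insert a smooth dyadic partition of unity whose pieces are supported in $[2^{j-1},2^{j+1}]$ for $j\ge0$. There are $O(\log^3x)$ nonzero sums. In each of them, call the largest of the three dyadic parameters $C$ and the corresponding variable $c$. Let $P$ and $n$ be the products of the other two parameters and variables. Then $N=PC\le16N_0=x_1^{25/38}$ and $C\ge N^{1/3}$.

The coefficient of $n$ is $O(x^\vep)$. The periodic coefficient of $c$ is a fixed finite linear combination of functions $e(\omega c)$. The remaining factors form $N^{-2/3}$ times an inert function of $(n/P,c/C)$. By Lemma \ref{lem:bilinear}, applied with $x_1$ in place of $x$, each sum contributes
\begin{equation*}
\ll x^{1/3}N^{-2/3}\cdot x^{17/38+\vep}N(xN)^{-1/3}=x^{17/38+\vep}.\qedhere
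\end{equation*}
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:bilinear}]
Put $X=x^{1/38}$ and $T=(xN)^{1/3}$, so that $T\le X^{21}$. The lemma is trivial if $T\le X^{17}$. We may therefore write
\begin{equation*}
T=X^{21-\alpha},\qquad N=X^{25-3\alpha},\qquad C=X^{25/3-\alpha+\gamma},\qquad\text{with }0\le\alpha\le4,\ \gamma\ge0.
\end{equation*}
Let $Q=T^2X^{-34}=X^{8-2\alpha}$. We have to show that $S\ll x^\vep NQ^{-1/2}$.

The second derivative test in $c$ gives $S\ll N(T^{1/2}/C+T^{-1/2})$. We have $Q\le T$ and $Q^{1/2}T^{1/2}/C=X^{37/6-\alpha/2-\gamma}$. So we may assume that
\begin{equation}\label{eq:gamma1}
\gamma\le37/6.
\end{equation}

\medskip
\emph{Step 1. Removing the coefficients.}
Fix a smooth $\varphi\ge0$ supported in $[-\frac1{10},\frac1{10}]$ with $\varphi(0)=1$, and put
\begin{equation*}
\Omega(q)=\frac1Q\sum_{j\in\Z}\varphi\Big(\frac jQ\Big)\varphi\Big(\frac{j+q}Q\Big).
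\end{equation*}
As a function of real $q$, this is supported in $|q|\le Q/5$ and satisfies $\Omega^{(i)}\ll Q^{-i}$. Let $z_c$ be any sequence supported on $c\ll C$. Since $1\le Q\le C$, averaging over the shifts $j$ with weights $\varphi(j/Q)$ and applying Cauchy's inequality gives
\begin{equation*}
\Big|\sum_cz_c\Big|^2\ll\frac CQ\sum_{q\in\Z}\Omega(q)\sum_cz_{c+q}\overline{z_c}.
\end{equation*}
Apply Cauchy's inequality to the sum over $n$ in $S$, and then this inequality to the sum over $c$. The terms with $q<0$ are the conjugates of those with $q>0$. After a smooth dyadic partition of the latter we obtain
\begin{equation*}
|S|^2\ll\frac NQ\Big(N+\sum_D|E(D)|\Big),
\end{equation*}
where $D$ runs over powers of $2$ with $1\le D\le Q$, and
\begin{equation*}
E(D)=\sum_{n,c,q}W\Big(\frac nP,\frac cC,\frac qD\Big)\,e\Big(3(xn)^{1/3}\big((c+q)^{1/3}-c^{1/3}\big)+\omega q\Big).
\end{equation*}
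Here $W$ is inert and supported in a fixed compact subset of $\R_{>0}^3$. It suffices to prove that $E(D)\ll x^\vep N$.

Write $D=X^{8-2\alpha-\beta}$ with $\beta\ge0$, and put
\begin{equation*}
\vartheta=\frac DC\le X^{-1/3},\qquad F=T\vartheta=X^{62/3-2\alpha-\beta-\gamma}.
\end{equation*}
By \eqref{eq:gamma1} we have $F\ge T/C\ge X^{13/2}$. In the variables $(\xi,u,v)=(n/P,c/C,q/D)$, the phase of $E(D)$ is $F\xi^{1/3}\kappa(u,v)+\omega q$, where
\begin{equation*}
\kappa(u,v)=\frac3\vartheta\big((u+\vartheta v)^{1/3}-u^{1/3}\big)\approx u^{-2/3}v.
\end{equation*}

Apply Lemma \ref{lem:B} to the sum over $n$, with $(u,v)$ as auxiliary variables. The Legendre transform of $\xi^{1/3}\kappa$ is $2(27y)^{-1/2}\kappa^{3/2}$. The dual weight is supported on $y\asymp1$, so there are $O(F/P)$ dual terms. Therefore
\begin{equation*}
E(D)\ll1+F^{1/2}CD\max|\cS|,
\end{equation*}
where the maximum is over sums of the form
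\begin{equation*}
\cS=\frac1{CD}\sum_{c,q}w_1\Big(\frac cC,\frac qD\Big)e\Big(Ff\Big(\frac cC,\frac qD\Big)+\omega q\Big),
\end{equation*}
with $w_1$ inert, $f\approx\lambda u^{-1}v^{3/2}$ and $\lambda\asymp1$. We are reduced to showing that
\begin{equation}\label{eq:goal}
\cS\ll x^\vep Z^{-1},\qquad\text{where }Z=\frac{F^{1/2}CD}{N}=X^{5/3-\alpha-3\beta/2+\gamma/2}.
\end{equation}

The second derivative test in $c$ gives $\cS\ll F^{1/2}/C+F^{-1/2}$. Here
\begin{equation*}
ZF^{1/2}/C=X^{11/3-\alpha-2\beta-\gamma},\qquad ZF^{-1/2}=X^{-26/3-\beta+\gamma}.
\end{equation*}
The second quantity is at most $1$ by \eqref{eq:gamma1}. Thus \eqref{eq:goal} holds if $\gamma\ge11/3$, and we may assume that
\begin{equation}\label{eq:gamma2}
\gamma\le11/3.
\end{equation}

\medskip
\emph{Step 2. Differencing and Poisson summation in two variables.}
Apply Lemma \ref{lem:A} with $M=(C,D)$ and
\begin{equation*}
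\rho=Z(CD)^{-1/2}=X^{-13/2+\alpha/2-\beta}\le X^{-9/2}.
\end{equation*}
The first term in that lemma is $Z^{-2}$. Fix a nonzero shift $h$ and write $|\bar h|=\rho X^{-\delta}$ with $\delta\ge0$. To prove \eqref{eq:goal} it is enough to show that
\begin{equation}\label{eq:goal2}
Z^2X^{-\delta}|\cS_h|\ll x^\vep.
\end{equation}
The phase of $\cS_h$ is $F_1f_h$, where
\begin{equation*}
F_1=F|\bar h|=X^{85/6-3\alpha/2-2\beta-\gamma-\delta}.
\end{equation*}
We have $f_h\approx g$, with $g$ as in Lemma \ref{lem:model} and $\theta=\lambda\bar h/|\bar h|$. By part (1) of that lemma, \eqref{eq:Bbound} applies. As $D\le C$, it gives $\cS_h\ll F_1/(CD)+1/D+1/F_1$. Hence
\begin{equation*}
Z^2X^{-\delta}|\cS_h|\ll Y+X^{-14/3-2\beta+\gamma-\delta}+X^{-65/6-\alpha/2-\beta+2\gamma},
\end{equation*}
where
\begin{equation*}
Y=Z^2X^{-\delta}\frac{F_1}{CD}=X^{7/6-\alpha/2-4\beta-\gamma-2\delta}.
\end{equation*}
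The last two terms are at most $1$ by \eqref{eq:gamma2}. This proves \eqref{eq:goal2} when $Y\le1$.

Suppose now that $Y>1$. The dual lengths are
\begin{equation*}
V_1=\frac{F_1}C=X^{35/6-\alpha/2-2\beta-2\gamma-\delta},\qquad
V_2=\frac{F_1}D=X^{37/6+\alpha/2-\beta-\gamma-\delta}.
\end{equation*}
They satisfy $1\le Y^2\le V_1\le V_2$. In particular $F_1\ge C\ge X^{13/3}$, so the error term in \eqref{eq:B} is negligible. That formula gives
\begin{equation*}
\cS_h=\frac{F_1}{CD}\,\cS^*+O(x^{-A}),\qquad\cS^*=\cS(w_2,F_1\Phi;V),
\end{equation*}
with $w_2$ inert and $\Phi=f_h^*\approx g^*$. So \eqref{eq:goal2} will follow from
\begin{equation}\label{eq:goal3}
Y^2|\cS^*|^2\ll x^\vep.
\end{equation}

\medskip
\emph{Step 3. The dual sum.}
First let $\gamma\le2/3$. We use Lemma \ref{lem:dual}(1), in which
\begin{equation*}
\rho'=X^{-29/6-\alpha/2-5\beta/2+\gamma/2-\delta}\le X^{-9/2},\qquad
F_2=X^{28/3-2\alpha-9\beta/2-\gamma/2-2\delta}.
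\end{equation*}
We find that
\begin{align*}
Y^2F_2/(V_1V_2)&=X^{-1/3-3\alpha-19\beta/2+\gamma/2-4\delta},\\
Y^2F_2^{1/4}/V_1&=X^{-7/6-\alpha-57\beta/8-\gamma/8-7\delta/2},\\
Y^2F_2^{-3/4}&=X^{-14/3+\alpha/2-37\beta/8-13\gamma/8-5\delta/2}.
\end{align*}
All three are at most $1$, because $\gamma\le2/3$ and $\alpha\le4$.

Now let $\gamma>2/3$. We use Lemma \ref{lem:dual}(2), in which
\begin{equation*}
\rho'=X^{-23/6-3\alpha/2-7\beta-\gamma-3\delta},\qquad F_2=DY^2.
\end{equation*}
This time
\begin{align*}
Y^2F_2^{1/2}/V_2&=X^{4/3-3\alpha-23\beta/2-2\gamma-5\delta},\\
\big(Y^2F_2^{-1/6}\big)^6=Y^{10}/D&=X^{11/3-3\alpha-39\beta-10\gamma-20\delta},
\end{align*}
and both are at most $1$. Thus \eqref{eq:goal3} holds in each case, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:model}]
Put $p=\theta_1$ and $r=\frac32\theta_2$, so that
\begin{equation*}
g=ru^{-1}v^{1/2}-pu^{-2}v^{3/2}.
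\end{equation*}
Write $z=(u,v)$ and $t=v/u$. Direct differentiation shows that the Hessian of $g$ is
\begin{equation}\label{eq:G}
G(z)=\frac14u^{-5/2}t^{-3/2}
\begin{pmatrix}8t^2(r-3pt)&-2t(r-6pt)\\-2t(r-6pt)&-(r+3pt)\end{pmatrix}.
\end{equation}
Its determinant is
\begin{equation*}
\det G=-\frac34u^{-5}t^{-1}R(t),\qquad R(t)=r^2-4rpt+6p^2t^2=(r-2pt)^2+2p^2t^2.
\end{equation*}
Since $(p,r)\ne(0,0)$ and $t>0$, we have $R(t)>0$. This proves (1).

For the rest of the proof, $y$ and $z$ are related by the local diffeomorphism $y=\nabla g(z)$. Then $\nabla g^*=-z$ and $\nabla^2g^*=-G(z)^{-1}$.

Let $\psi=\theta'\cdot\nabla g^*$, so that $\nabla\psi=-G(z)^{-1}\theta'\ne0$. Replacing $z$ by $(1+s)z$ multiplies this vector by $(1+s)^{5/2}$. Hence $\nabla^2\psi$ is not the zero matrix.

Suppose that $\nabla\psi$ is constant up to $O(s^4)$ along a curve $y(s)$ with $y'(0)\ne0$. Let $z(s)$ be the corresponding curve, and put $\mu=G(z(0))^{-1}\theta'$. Then
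\begin{equation}\label{eq:curve}
G(z(s))\mu=\theta'+O(s^4).
\end{equation}
Take the scalar product with a nonzero vector $\mu'$ orthogonal to $\theta'$. By \eqref{eq:G} we get $\pi(t(s))=O(s^4)$, where
\begin{equation*}
\pi(t)=8\mu_1\mu_1'\,t^2(r-3pt)-2(\mu_1\mu_2'+\mu_2\mu_1')\,t(r-6pt)-\mu_2\mu_2'\,(r+3pt).
\end{equation*}
The numbers $\mu_1\mu_1'$, $\mu_1\mu_2'+\mu_2\mu_1'$ and $\mu_2\mu_2'$ are the coefficients of a product of two nonzero linear forms, so they are not all zero. The three polynomials which they multiply are linearly independent, since their orders of vanishing at $t=0$ are $2,1,0$ if $r\ne0$ and $3,2,1$ if $r=0$. Thus $\pi$ is a nonzero polynomial of degree at most $3$, and this forces $t'(0)=0$.

Differentiating \eqref{eq:curve} at $s=0$ now gives $-\frac52(u'(0)/u(0))\theta'=0$. Hence $u'(0)=0$ as well. So $z'(0)=0$ and $y'(0)=0$, a contradiction. This proves (2).

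For (3), we note that
\begin{equation*}
y_1=u^{-3/2}\phi_1(t),\qquad\frac{\partial^2g^*}{\partial y_2^2}=-\frac{G_{11}}{\det G}=\frac83u^{5/2}\phi_2(t),
\end{equation*}
where
\begin{equation*}
\phi_1(t)=t^{1/2}(2pt-r),\qquad\phi_2(t)=\frac{t^{3/2}(r-3pt)}{R(t)}.
\end{equation*}
If $\phi_1(t)=0$, then $r=2pt$ and $p\ne0$, so that $\phi_1'(t)\ne0$ and $\phi_2(t)\ne0$. In particular $\phi_1$ and $\phi_1'$ have no common zero. On a line $y_1=\text{const}$ we therefore have
\begin{equation*}
\Big(\frac{du}{dy_2},\frac{dt}{dy_2}\Big)=\Lambda\cdot\big(2u\phi_1',\,3\phi_1\big)
\end{equation*}
for some smooth nonvanishing function $\Lambda$. It follows that
\begin{equation*}
\frac{\partial^3g^*}{\partial y_2^3}=\frac83\Lambda u^{5/2}\big(5\phi_1'\phi_2+3\phi_1\phi_2'\big).
\end{equation*}
This is nonzero at a point where $\phi_1=0$. At any other point $dt/dy_2\ne0$, and a calculation gives
\begin{equation*}
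5\phi_1'\phi_2+3\phi_1\phi_2'=-\frac{t}{R(t)^2}\Big(324(pt)^4-432(pt)^3r+252(pt)^2r^2-70(pt)r^3+7r^4\Big).
\end{equation*}
The bracket is a nonzero polynomial in $t$ of degree at most $4$. So $\partial^3g^*/\partial y_2^3$ vanishes to order at most $4$ along the line, which is (3).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:dual}]
For (1), apply Lemma \ref{lem:A} with $M=V$ and with $\rho'$ in place of $\rho$. The first term in that lemma is $Y^{-2}$. Consider a shift with $|\bar h|=\sigma\rho'$, where $0<\sigma\le1$. The differenced phase is $\sigma F_2\Phi_h$, and $\Phi_h\approx\theta'\cdot\nabla g^*$ with $|\theta'|=1$. These models form a compact family, and they are tame by Lemma \ref{lem:model}(2). Lemma \ref{lem:2D} now gives
\begin{equation*}
\sigma|\cS^*_h|\ll\sigma\Big(\frac{\sigma F_2}{V_1V_2}+\frac{(\sigma F_2)^{1/4}}{V_1}+(\sigma F_2)^{-3/4}\Big).
\end{equation*}
The right side is largest at $\sigma=1$, and (1) follows.

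For (2), fix one of the $O(V_1)$ values of the first summation variable. Apply Lemma \ref{lem:A} with $k=1$ to the sum over the second variable. The first term is $(\rho'V_2)^{-1}=Y^{-2}$. Now $\Phi_h\approx\pm\partial g^*/\partial y_2$, so by Lemma \ref{lem:model}(3) we may use Lemma \ref{lem:1D} with $\ell=6$. For $|\bar h|=\sigma\rho'$ it gives
\begin{equation*}
\sigma|\cS^*_h|\ll\sigma\Big(\frac{(\sigma F_2)^{1/2}}{V_2}+(\sigma F_2)^{-1/6}\Big),
\end{equation*}
which is again largest at $\sigma=1$. The bound is uniform in the first variable, and averaging over that variable completes the proof.
\end{proof}

\begin{thebibliography}{KPY}

\bibitem[At]{At} F.~V. Atkinson, \emph{A divisor problem}, Quart. J. Math. Oxford Ser. \textbf{12} (1941), 193--200.

\bibitem[CI]{CI} F.~Chamizo and H.~Iwaniec, \emph{On the sphere problem}, Rev. Mat. Iberoamericana \textbf{11} (1995), 417--429.

\bibitem[Ch]{Ch} J.-R. Chen, \emph{On the divisor problem for $d_3(n)$}, Sci. Sinica \textbf{14} (1965), 19--29.

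\bibitem[FI]{FI} J.~B. Friedlander and H.~Iwaniec, \emph{Summation formulae for coefficients of $L$-functions}, Canad. J. Math. \textbf{57} (2005), 494--505.

\bibitem[GK]{GK} S.~W. Graham and G.~Kolesnik, \emph{Van der Corput's method of exponential sums}, London Math. Soc. Lecture Note Ser. 126, Cambridge University Press, 1991.

\bibitem[Gu]{Guo} J.~Guo, \emph{On lattice points in large convex bodies}, Acta Arith. \textbf{151} (2012), 83--108.

\bibitem[HB]{HB} D.~R. Heath-Brown, \emph{The growth rate of the Dedekind zeta-function on the critical line}, Acta Arith. \textbf{49} (1988), 323--339.

\bibitem[H\"o]{Ho} L.~H\"ormander, \emph{The analysis of linear partial differential operators I}, 2nd ed., Springer, 1990.

\bibitem[KPY]{KPY} E.~M. K{\i}ral, I.~Petrow and M.~P. Young, \emph{Oscillatory integrals with uniformity in parameters}, J. Th\'eor. Nombres Bordeaux \textbf{31} (2019), 145--159.

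\bibitem[Ko]{Ko} G.~Kolesnik, \emph{On the estimation of multiple exponential sums}, in: Recent progress in analytic number theory, Vol.~1 (Durham, 1979), Academic Press, 1981, 231--246.

\bibitem[M\"u]{Mu} W.~M\"uller, \emph{On the distribution of ideals in cubic number fields}, Monatsh. Math. \textbf{106} (1988), 211--219.

\bibitem[Ti]{Ti} E.~C. Titchmarsh, \emph{The theory of the Riemann zeta-function}, 2nd ed., revised by D.~R. Heath-Brown, Oxford University Press, 1986.

\end{thebibliography}

\end{document}
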